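\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\cal A}}
\newcommand{\R}{{\cal R}}
\renewcommand{\O}{{\cal O}}
\newcommand{\asdim}{\mathop{\rm asdim}\nolimits}
\newcommand{\pf}{\underline{Proof.} }

\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}

\begin{document}
\begin{center}
{\large ON PERIODIC GROUPS OF FINITE ASYMPTOTIC DIMENSION}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that an infinite finitely generated periodic group can have finite asymptotic dimension.
For every $d\ge 2$ we construct an infinite simple group of asymptotic dimension exactly $d$ whose
proper non-trivial subgroups all have prime order. Some of our examples have Kazhdan's property (T).
The groups are limits of small cancellation quotients of a hyperbolic group, and a prescribed
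malnormal quasiconvex subgroup can be kept isometrically embedded in the limit.
\end{abstract}

\section{Introduction}
Let $X$ be a metric space. An {\it $r$-chain} in $X$ is a finite sequence of points in which consecutive
terms are at distance at most $r$. The {\it $r$-components} of a subset are its maximal parts connected by
$r$-chains.

\vspace{.15cm}
\underline{\bf Definition.} The space $X$ is {\it $(k,r,D)$-colorable} if its points can be colored in $k$
colors so that every monochromatic $r$-chain has diameter at most $D$. One writes $\asdim X\le d$ if for
every $r$ there is $D$ such that $X$ is $(d+1,r,D)$-colorable.

\vspace{.15cm}
The least such $d$ is Gromov's {\it asymptotic dimension} of $X$ (see \cite{Gr,BD}). For a finitely generated
group with a word metric it does not depend on the generating set. We give every quotient of a group
$G=\langle\A\rangle$ the word metric defined by the image of $\A$.

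Asymptotic dimension is finite for hyperbolic groups \cite{Gr,Roe}, for groups hyperbolic relative to subgroups
of finite asymptotic dimension \cite{Os1}, and, by a theorem of Sledd \cite{Sl}, for all finitely generated
$C'(1/6)$-groups, finitely presented or not. For periodic groups the known results point the other way.
Smith \cite{Sm} proved that the first Grigorchuk group has infinite asymptotic dimension, and Coulon and
Gruber \cite{CG} found groups of finite exponent containing expanders.

This leaves the Burnside problem for groups of finite asymptotic dimension:
{\it is a finitely generated periodic group of finite asymptotic dimension necessarily finite?}
To the best of our knowledge the question has remained open. We answer it negatively.

A subgroup $H\le G$ is called {\it malnormal} if $H\cap gHg^{-1}=\{1\}$ for all $g\in G\setminus H$; the
trivial subgroup is allowed. Our main result is

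\begin{thm}\label{main}
Let $d\ge2$, let $G$ be a non-elementary hyperbolic group with a finite $K(G,1)$ of dimension at most $d$,
and let $H\ne G$ be a malnormal quasiconvex subgroup. Then there is an epimorphism $\phi:G\to M$ such that

$\bf 1)$ $M$ is an infinite simple group;

$\bf 2)$ $\asdim M\le d$;

$\bf 3)$ $\phi$ maps $H$ isometrically onto a proper malnormal subgroup of $M$;

$\bf 4)$ every proper non-trivial subgroup of $M$ has prime order or is conjugate to a subgroup of $\phi(H)$;

$\bf 5)$ if $G$ is the fundamental group of a closed hyperbolic $d$-manifold, then $\asdim M=d$.
\end{thm}

Quotients with properties like 1) and 4) for $H=\{1\}$, the {\it Tarski monsters}, are due to Ol'shanskii
\cite{Ol}; see \cite{OOS} for their geometry and \cite{AF,Er} for recent work on other properties.
Minasyan \cite[Cor. 3]{Min} obtained torsion-free quotients in which all proper subgroups are conjugate into a given
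hyperbolic group. The new assertions are 2) and 5).

\begin{cor}\label{tarski}
For every $d\ge2$ there is an infinite $2$-generated simple periodic group of asymptotic dimension $d$,
all of whose proper non-trivial subgroups have prime order.
\end{cor}

\begin{cor}\label{kazhdan}
There is an infinite periodic group with property (T) and finite asymptotic dimension. In particular,
a finitely generated non-amenable periodic group can have property A and an exact reduced $C^*$-algebra.
\end{cor}

\begin{cor}\label{thrifty}
A torsion-free hyperbolic group $H$ with $\asdim H\ge3$ embeds isometrically into a finitely generated simple
group $M$ with $\asdim M=\asdim H$, in such a way that every infinite proper subgroup of $M$ is conjugate into $H$.
\end{cor}

The primes occurring in these groups are unbounded. We make no claim about groups of finite exponent, about
Assouad--Nagata dimension, or about the value $d=1$.

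One ingredient is an idea of Minasyan's paper \cite{Min}. By Ol'shanskii's analog of Greendlinger's lemma, a
geodesic can be disturbed in a small cancellation quotient only if some relator follows it for a long time.
In \cite{Min} the relators are chosen so that they cannot follow a given quasiconvex set, and the quotient map is then
an isometry on that set. This gives part 3). For part 2) we apply Ol'shanskii's lemma, with an estimate from \cite{Min}, to {\it all} geodesics
of the quotient. Two geodesics heading for the identity can separate only by following one relator in opposite
directions, so three of them cannot separate at the same place (lemma \ref{three}). This yields colorings with a
number of colors independent of the length of the relator.

That number still depends on the group being factored, and naively the numbers multiply along an infinite
sequence of quotients. We avoid this by an induction from large scales to small ones, in which the number of
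colors is brought back to $d+1$ at every step (lemma \ref{limit}).

Several tools are borrowed. The passage from geodesics to colorings follows \cite{Roe,Sl}. Reducing the number
of colors by the finite union theorem is a device used, in other settings, in \cite{Ya,CJMST}. The control of
dimension under Dehn filling by the Cohen--Lyndon property follows \cite{Sun,PS}.

\section{Preliminary Information}
Throughout this section $G$ is a hyperbolic group with a finite symmetrized generating set $\A$. Triangles in the
Cayley graph $\Gamma(G,\A)$ are $\delta$-slim, so quadrangles are $2\delta$-slim. We write $|g|$ for the word length,
$\|p\|$ for the length of a path or a word, and $\O_C(Z)$ for the closed $C$-neighborhood of $Z$.

A path is {\it $(\lambda,c)$-quasigeodesic}, where $0<\lambda\le1$, if the ends of each of its subpaths $q$ are at
distance at least $\lambda\|q\|-c$. A word is $(\lambda,c)$-quasigeodesic if the paths it labels in $\Gamma(G,\A)$ are.
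We use freely that quasigeodesics with the same ends, finite or infinite, are at a Hausdorff distance bounded in terms of
$\delta,\lambda,c$, and that a finitely generated subgroup is quasiconvex if and only if it is undistorted.

A group is {\it elementary} if it is virtually cyclic. For $g$ of infinite order, $E(g)$ denotes the maximal
elementary subgroup containing $g$. Subgroups $A,B\le G$ will be called {\it transverse} if
$A\cap gBg^{-1}=\{1\}$ for all $g\in G$.

\begin{lemma}\label{cosets}
Let $C\ge0$. If $A$ and $B$ are transverse, then the diameter of $\O_C(fA)\cap\O_C(gB)$ is bounded independently of
$f,g\in G$. The same holds if $A=B$ is malnormal and $fA\neq gA$.
\end{lemma}

\pf Two points of the intersection give $a_1,a_2\in fA$ and $b_1,b_2\in gB$ such that the elements
$u_i=a_i^{-1}b_i$ have length at most $2C$. Then $a_1^{-1}a_2\in A\cap u_1Bu_2^{-1}$. This set has at most one element,
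because $A\cap u_1Bu_1^{-1}=\{1\}$. So there are finitely many possibilities for $a_1^{-1}a_2$. $\square$

\begin{lemma}\label{broken} {\normalfont (see \cite[Lemmas 2.7, 4.2]{Min})}
Let $a\in G$ have infinite order and let $Z\subset G\setminus E(a)$ be finite. Fix words over $\A$ for $a$ and for
the elements of $Z$. There are $\lambda_0,c_0,m_0$ such that every word $a^{n_0}z_1a^{n_1}\cdots z_sa^{n_s}$ with
$z_i\in Z^{\pm1}$ and $|n_i|\ge m_0$ is $(\lambda_0,c_0)$-quasigeodesic.
\end{lemma}

Bestvina and Mess \cite[Cor. 1.4]{BM} proved that $\dim\partial G+1$ is the largest $k$ with $H^k(G;\Z G)\ne0$.
Buyalo and Lebedeva \cite{BL} proved that $\asdim G=\dim\partial G+1$. If $G$ acts properly and cocompactly on a
contractible complex $X$, then $H^k(G;\Z G)\cong H^k_c(X)$ (see \cite[VIII.7]{Br}). Together these facts give

\begin{lemma}\label{dim}
If a hyperbolic group acts properly and cocompactly on a contractible CW-complex of dimension at most $d$, then its
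asymptotic dimension is at most $d$.
\end{lemma}

If $P,H\le G$ are transverse, malnormal and quasiconvex, then $G$ is hyperbolic relative to $\{P,H\}$ and relative to
$P$ \cite[Thm. 7.11]{Bow}. Part (a) of the next lemma is therefore a case of the Dehn filling theorem
\cite[Thm. 1.1]{Os3}, combined with standard properties of relatively hyperbolic groups \cite{Os2}.
Part (b) is the Cohen--Lyndon theorem of Sun \cite{Sun}.

\begin{lemma}\label{filling}
For $P$ and $H$ as above there is a finite set $F\subset P\setminus\{1\}$ with the following property. Let $N\lhd P$
be disjoint from $F$, with $P/N$ hyperbolic, and let $\cal N$ be the normal closure of $N$ in $G$. Then

(a) $\bar G=G/{\cal N}$ is hyperbolic, $\bar P=P/N$ and $H$ embed into it as quasiconvex subgroups, and the
subgroups $H\cap\bar P$ and $H\cap gHg^{-1}$, $g\in\bar G\setminus H$, are finite;

(b) $\cal N$ is the free product of the subgroups $tNt^{-1}$, where $t$ runs over some left transversal of
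$P{\cal N}$ in $G$.
\end{lemma}

\section{Auxiliary Lemmas}
We say that a metric space $X$ is {\it $D$-locally modelled} on $Y$ if every subset of $X$ of diameter at most $D$ is
isometric to a subset of $Y$. An epimorphism of groups is {\it $L$-injective} if its kernel has no non-trivial
elements of length at most $L$. A composition of $L$-injective epimorphisms is $L$-injective.

\begin{lemma}\label{lift}
If $G\to\bar G$ is $3D$-injective, then $\bar G$ is $D$-locally modelled on $G$.
\end{lemma}

\pf Let $Z\subset\bar G$ have diameter at most $D$. Lift one point $z_0\in Z$ to $\tilde z_0$, and lift each $z\in Z$ to
a point $\tilde z$ within $D$ of $\tilde z_0$. The element $\tilde z^{-1}\tilde z'$ differs from a shortest preimage
of $z^{-1}z'$ by an element of the kernel of length at most $3D$. Hence the two coincide. $\square$

\begin{lemma}\label{product}
Let $X$ be $(k,r,D)$-colorable and $D$-locally modelled on a $(l,s,E)$-colorable space $Y$, where $s\le r$. Then $X$ is
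$(kl,s,E)$-colorable.
\end{lemma}

\pf Embed each $r$-component of each color class into $Y$. This gives every point a second color. An $s$-chain on
which both colors are constant lies in one such component, so its diameter is at most $E$. $\square$

\vspace{.15cm}
The next lemma is a quantitative form of the finite union theorem \cite{BD}. Its constants do not depend on $E$.

\begin{lemma}\label{reset}
Let $\asdim Y\le d$. For all $k$ and $r$ there are $S$ and $D$ such that the following holds. If, for some $E$, a space
$X$ is $(k,S,E)$-colorable and $E$-locally modelled on $Y$, then $X$ is $(d+1,r,D)$-colorable.
\end{lemma}

\pf Choose a function $f$ such that $Y$ is $(d+1,s,f(s))$-colorable for every $s$. Put
$$D_1=f(r),\qquad D_{i+1}=f(D_i+2r)+2D_i+2r,\qquad D=D_k,\qquad S=D_k+2r.$$
Let $X_1,\dots,X_k$ be the color classes of $X$. By lemma \ref{product} each $X_i$ is $(d+1,s,f(s))$-colorable for all
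$s\le S$.

We show by induction that $U_i=X_1\cup\dots\cup X_i$ is $(d+1,r,D_i)$-colorable. Given such a coloring of $U_i$,
extend it to $X_{i+1}$ by a $(d+1,D_i+2r,f(D_i+2r))$-coloring using the same $d+1$ colors. In a monochromatic
$r$-chain every run of points of $U_i$ has diameter at most $D_i$. So the points of the chain lying in $X_{i+1}$ form a
$(D_i+2r)$-chain, and have diameter at most $f(D_i+2r)$. If there are such points, all the others are within $D_i+r$ of
them. In either case the chain has diameter at most $D_{i+1}$. $\square$

\begin{lemma}\label{limit}
Let $M$ be the inductive limit of epimorphisms $G_0\to G_1\to\cdots$ of finitely generated groups with
$\asdim G_j\le d$. Assume that there are numbers $k_j$, $s_j$, $S_j$, $D_j$, $E_j$ such that for every $j$

(i) $S_j$ and $D_j$ are given by lemma \ref{reset} for $Y=G_j$, $k=(d+1)k_j$ and $r=s_j$;

(ii) $G_{j+1}$ is $(k_j,S_j,E_j)$-colorable;

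(iii) $s_{j+1}\ge\max\{S_j,j\}$;

(iv) $G_j\to G_{j+1}$ is $L_j$-injective, where $L_j=3\max\{j,D_0,E_0,\dots,D_j,E_j\}$.

\noindent Then $\asdim M\le d$.
\end{lemma}

\pf Fix $m$. We prove by downward induction on $j\le m$ that $G_m$ is $(d+1,s_j,D_j)$-colorable. For $j=m$ this is
lemma \ref{reset} with $X=Y=G_m$.

Suppose the claim holds for $j+1$. By (iv) and lemma \ref{lift}, $G_m$ is $D_{j+1}$-locally modelled on $G_{j+1}$.
By (ii), (iii) and lemma \ref{product}, $G_m$ is then $((d+1)k_j,S_j,E_j)$-colorable. It is also $E_j$-locally modelled
on $G_j$. Now (i) gives the claim for $j$.

Every finite subset of $M$ is isometric to a subset of $G_m$ for all large $m$, so it is $(d+1,s_j,D_j)$-colorable.
By compactness, so is $M$. Finally, $s_j\to\infty$. $\square$

\section{Small Cancellations over Hyperbolic Groups}\label{sc}
We first recall what we need from \cite{Ol}; see also \cite[Sec. 6]{Min}. Let $G$ be hyperbolic and let $\R$ be a set of
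words over $\A$ closed under inversion and cyclic permutation.

The condition $C(\varepsilon,\mu,\lambda,c,\rho)$ requires that the words of $\R$ be $(\lambda,c)$-quasigeodesic and of
length at least $\rho$, and that the following hold. If $U,U'$ are prefixes of $R,R'\in\R$, and in $G$ one has
$U'=YUZ$ and $YRY^{-1}\ne R'$ for some words $Y,Z$ of length at most $\varepsilon$, then
$\max\{\|U\|,\|U'\|\}<\mu\|R\|$.

Diagrams over $\bar G=G/\langle\R^G\rangle$ have two kinds of faces: those labelled by relations of $G$, and
$\R$-faces. Every word trivial in $\bar G$ labels the boundary of a reduced circular diagram.
An {\it $\varepsilon$-contiguity subdiagram} of an $\R$-face $\Pi$ to a section $q$ of the boundary is a disc without
$\R$-faces, bounded by an arc $u$ of $\partial\Pi$, an arc $v$ of $q$ and two paths of length at most $\varepsilon$.
Its {\it degree} is $\|u\|/\|\partial\Pi\|$.

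\begin{lemma}\label{green} {\normalfont (\cite[Lemma 6.6]{Ol}, in the form of \cite[Lemma 6.2]{Min})}
Given $G$ and $\lambda$, there is $\mu_0>0$ such that for all $\mu\in(0,\mu_0]$ and $c\ge0$ there are
$\varepsilon,\rho$ with the following property. Let $\R$ satisfy $C(\varepsilon,\mu,\lambda,c,\rho)$. Consider a reduced
circular diagram that has an $\R$-face and whose boundary consists of at most four $(\lambda,c)$-quasigeodesic sections.
Then some $\R$-face has disjoint $\varepsilon$-contiguity subdiagrams to the sections, at most one to each, whose
degrees add up to more than $1-23\mu$.
\end{lemma}

For the rest of the section we fix a malnormal quasiconvex free subgroup $P\le G$ and a finite basis of $P$.

\vspace{.15cm}
\underline{\bf Definition.} A sequence $(w_n)$ of cyclically reduced words in this basis is {\it admissible} if
$\|w_n\|\to\infty$ and the common prefixes of distinct cyclic permutations of $w_n^{\pm1}$ have length $o(\|w_n\|)$.

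\vspace{.15cm}
Fix such a sequence and put $\bar G_n=G/\langle w_n^G\rangle$. Spell each basis element by a word over $\A$.
Since $P$ is undistorted, the spellings of all reduced words are $(\lambda,c)$-quasigeodesic for some fixed $\lambda,c$.
Let $R_n$ be the spelling of $w_n$, let $\rho_n=\|R_n\|$, and let $\R_n$ consist of the cyclic permutations of
$R_n^{\pm1}$. Choose $\mu\le\mu_0$ so that
$$\eta=50\mu\le\lambda^2/100,$$
and take $\varepsilon,\rho$ from lemma \ref{green}. The symbols $O(1)$ and $o(1)$ refer to $n\to\infty$. They are
uniform in all the paths and diagrams considered.

Every coset $gP$ is the vertex set of a copy of the Cayley tree of $P$. An {\it axis} is a line in one of these trees
labelled, in one of its two directions, by $\cdots w_nw_n\cdots$. We draw it in $\Gamma(G,\A)$ by spelling its edges.
Thus axes are $(\lambda,c)$-quasigeodesic, and every path labelled by a word from $\R_n$ lies on an axis.

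\begin{lemma}\label{axes}
For each $C$ and distinct axes $\ell,\ell'$, the set $\O_C(\ell)\cap\O_C(\ell')$ has diameter $o(\rho_n)$.
For large $n$ the system $\R_n$ satisfies $C(\varepsilon,\mu,\lambda,c,\rho)$.
\end{lemma}

\pf If the axes belong to different cosets, use lemma \ref{cosets}. Suppose they belong to the same tree. Two points of the
intersection give two vertices of $\ell$ at tree distance $O(1)$ from $\ell'$. So all but $O(1)$ of the segment between
these vertices is common to the two lines. A common segment of distinct axes is labelled by a common prefix of distinct
cyclic permutations of $w_n^{\pm1}$. This proves the first claim.

Now let $U'=YUZ$ be as in the definition of the condition. Consider an axis reading $R'$ from the vertex $1$ and an axis
reading $R$ from the vertex $Y$. If they are distinct, then $\|U\|$ and $\|U'\|$ are $o(\rho_n)$. If they coincide and
are read in opposite directions, then $\|U\|+\|U'\|=O(1)$, because the axis is quasigeodesic. If they coincide and are
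read in the same direction, then both $YRY^{-1}$ and $R'$ translate this line of the tree by $\|w_n\|$ in that
direction. Hence they are equal in $G$. $\square$

\vspace{.15cm}
From now on $n$ is large. Consider a contiguity subdiagram of degree $\xi$ with arcs $u$ and $v$. Since $u$ is
quasigeodesic,
\begin{equation}\label{low}
\|v\|\ge\lambda\xi\rho_n-c-2\varepsilon .
\end{equation}
Suppose in addition that the section containing $v$ is geodesic in $\bar G_n$. Going around the other side of the face
gives $\|v\|\le(1-\xi)\rho_n+2\varepsilon$. Together with (\ref{low}) this yields
\begin{equation}\label{up}
\xi\le\frac1{1+\lambda}+o(1)\le1-\frac\lambda2+o(1).
\end{equation}
This estimate and part (b) below are the argument of \cite[Sec. 8]{Min}.

\begin{lemma}\label{isom}
For large $n$,

(a) the map $G\to\bar G_n$ is $(\lambda\rho_n/3)$-injective;

(b) it is an isometry on a given quasiconvex subgroup $H$ transverse to $P$.
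\end{lemma}

\pf (a) Apply lemma \ref{green} to a geodesic word for a non-trivial element of the kernel, regarded as a single section.
The degree of the contiguity exceeds $1/2$, so the claim follows from (\ref{low}).

(b) Let $U$ be a geodesic word for $h\in H$, and suppose that the image of $h$ has a shorter geodesic word $Z$.
A reduced diagram for $U=Z$ has an $\R_n$-face. By lemma \ref{green} and (\ref{up}), some face has contiguity degree at
least $\lambda/3$ to the section $U$. Since $H$ is quasiconvex, we obtain two points at distance at least
$\lambda^2\rho_n/4$, both within $O(1)$ of $H$ and of one coset of $P$. For large $n$ this contradicts lemma
\ref{cosets}. $\square$

\vspace{.15cm}
For a geodesic $p$, let $p(t)$ be its point at distance $t$ from the start.

\begin{lemma}\label{three}
Fix integers $T\ge0$ and $t_0>T+2\delta$. For large $n$ the following holds in the Cayley graph of $\bar G_n$.
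Let $p_1,p_2,p_3$ be geodesics of the same length $h\ge t_0$ that end at $1$ and start at vertices pairwise within
distance $T$. Then $d(p_i(t_0),p_j(t_0))\le4\delta$ for some $i\ne j$.
\end{lemma}

\pf Assume the contrary. By lemmas \ref{isom}(a) and \ref{lift} the three starting points lift isometrically to $G$.
Lift the $p_i$ to paths $\tilde p_i$ beginning at these points; they are geodesics in $\Gamma(G,\A)$.
Let $p,q$ be any two of the $p_i$.

{\it Step 1: the lifts diverge.} We claim that
\begin{equation}\label{div}
d(\tilde p(t),\tilde q(t))\ge2(t-t_0)-4\delta\qquad\mbox{for } t_0\le t\le h.
\end{equation}
Define the height of a point of $\Gamma(G,\A)$ as the distance from its image to $1$. Height is $1$-Lipschitz, and equals
$h-t$ at $\tilde p(t)$ and at $\tilde q(t)$.

Consider the quadrangle with vertices $\tilde p(0),\tilde p(t),\tilde q(t),\tilde q(0)$. The point $\tilde p(t_0)$ is not
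$2\delta$-close to the side $[\tilde p(0),\tilde q(0)]$, since $t_0>T+2\delta$. If it were $2\delta$-close to some
$\tilde q(t')$, comparing heights would give $|t'-t_0|\le2\delta$. Then $d(p(t_0),q(t_0))\le4\delta$, contrary to our
assumption. So it is $2\delta$-close to the side $[\tilde p(t),\tilde q(t)]$. Its height exceeds that of both ends of this
side by $t-t_0$, and (\ref{div}) follows.

Our assumption also gives $h-t_0>2\delta$. By (\ref{div}), the ends $\tilde p(h)$ and $\tilde q(h)$ are then distinct
preimages of $1$. So $2h+T>\lambda\rho_n/3$, and $h\ge\eta\rho_n$.

{\it Step 2: a face lies between $p$ and $q$.} Let $t_1$ be the least integer $t\ge\eta\rho_n$ with
$d(p(t),q(t))\le\eta\rho_n$. It exists because $p(h)=q(h)$. Join $p(0)$ to $q(0)$ by a geodesic $s$, and $p(t_1)$ to
$q(t_1)$ by a geodesic $e$. By (\ref{div}), the quadrangle with sides $s$, $p[0,t_1]$, $e$, $q[0,t_1]$ does not lift to a
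closed path in $G$. Hence a reduced diagram for it has an $\R_n$-face. Let $\Pi$ be the face given by lemma \ref{green}.

By (\ref{low}), the contiguity degree of $\Pi$ to $s$ is $o(1)$, and its degree to $e$ is at most $\eta/\lambda+o(1)$.
Applying (\ref{up}) to one of the two remaining sides, we see that the degree to the other one is at least
$$\lambda/2-23\mu-\eta/\lambda-o(1)\ge\lambda/3.$$
Thus $\Pi$ is contiguous to arcs $p[\alpha,\alpha']$ and $q[\beta,\beta']$, each of length at least $\lambda^2\rho_n/4$.

{\it Step 3: this face starts early.} The face $\Pi$ and these two contiguity subdiagrams separate $s$ from $e$ in the
diagram. Let $\gamma$ be the arc of $\partial\Pi$ between the two subdiagrams on the side of $s$. It contains no part of
the contiguity arc to $e$. Therefore $\|\gamma\|\le23\mu\rho_n+O(1)$, and
$$d(p(\alpha),q(\beta))\le\|\gamma\|+2\varepsilon\le24\mu\rho_n.$$
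Comparing distances to $1$ gives $|\alpha-\beta|\le24\mu\rho_n$. So $d(p(\alpha),q(\alpha))<\eta\rho_n$. Since
$\alpha<t_1$, the choice of $t_1$ forces $\alpha<\eta\rho_n$. Likewise $\beta<\eta\rho_n$.

Consider the closed path formed by $s$, $p[0,\alpha]$, $q[0,\beta]$, $\gamma$ and the two short sides of the contiguity
subdiagrams adjacent to $\gamma$. Its length is at most $3\eta\rho_n<\lambda\rho_n/3$, so it lifts to a closed path in $G$.
The contiguity subdiagrams have no $\R_n$-faces, so their boundaries lift to closed paths too. Hence there is a single axis
$\ell_{pq}$, through the lift of $\gamma$, passing within $\varepsilon$ of the ends of both $\tilde p[\alpha,\alpha']$ and
$\tilde q[\beta,\beta']$. These two geodesic arcs then lie within $O(1)$ of $\ell_{pq}$.

Put $\tau=\lambda^2\rho_n/8$. As $\eta\rho_n\le\tau$, we have shown that the four points $\tilde p(\tau)$,
$\tilde p(2\tau)$, $\tilde q(\tau)$, $\tilde q(2\tau)$ are within $O(1)$ of $\ell_{pq}$.

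{\it Step 4: conclusion.} The axes $\ell_{p_1p_2}$ and $\ell_{p_1p_3}$ both pass near $\tilde p_1(\tau)$ and
$\tilde p_1(2\tau)$. By lemma \ref{axes} they coincide. So the three points $\tilde p_i(\tau)$ lie within $O(1)$ of one
quasigeodesic. One of the three distances between them is therefore the sum of the other two, up to $O(1)$.
But by (\ref{div}) each of these distances is $2\tau+O(1)$. This is impossible for large $n$. $\square$

\begin{lemma}\label{uniform}
There is $k$ such that for every $S$ there is $E$ for which $\bar G_n$ is $(k,S,E)$-colorable for all large $n$.
\end{lemma}

\pf Let $b$ be the number of elements of $G$ of length at most $4\delta$, and put $k=4b$. We may assume that $S\in\N$.
Put $T=kS$ and fix an integer $L>8T+2\delta$.

For every $y\in\bar G_n$ choose a geodesic from $y$ to $1$. If $mL\le|y|<(m+1)L$ with $m\ge2$, let $\pi(y)$ be the vertex
of length $(m-1)L$ on this geodesic. If $|y|<2L$, put $\pi(y)=1$. Thus $d(y,\pi(y))<2L$.

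We claim that, for large $n$, the map $\pi$ takes at most $k$ values on any ball $\O_T(x)$. At most two values of $m$ occur
in the ball. Fix one with $m\ge2$. The corresponding geodesics pass through vertices of length $h=|x|-T$, which are
pairwise within $6T$. From there they reach the values of $\pi$ after time $t_0=h-(m-1)L$, and $6T+2\delta<t_0<2L$.
Lemma \ref{three} applies, with finitely many possible $t_0$. So among any three of these values two are within
$4\delta$ of each other. Hence there are at most $2b$ of them, and the claim follows.

Let $\Sigma_i(x)=\pi(\O_{iS}(x))$. These sets increase with $i$, and $\Sigma_k(x)$ has at most $k$ elements. So
$\Sigma_i(x)=\Sigma_{i+1}(x)$ for some $i\in\{0,\dots,k-1\}$. Take such an $i$ as the color of $x$.
If $x,y$ have color $i$ and $d(x,y)\le S$, then $\Sigma_i(y)\subseteq\Sigma_{i+1}(x)=\Sigma_i(x)$, and symmetrically.
Thus $\Sigma_i$ is constant along a monochromatic $S$-chain. The chain lies within $T+2L$ of any point of this set, and we
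can take $E=2T+4L$. $\square$

\section{Main Construction}
Fix $d\ge2$.

\vspace{.15cm}
\underline{\bf Definition.} A {\it $d$-pair} $(G,H)$ consists of a non-abelian hyperbolic group $G$ and a proper
torsion-free malnormal quasiconvex subgroup $H$. We require that there be a contractible cocompact $G$-CW-complex $X$ of
dimension at most $d$ in which only vertices can have non-trivial stabilizers, each of these having odd prime order.

\begin{lemma}\label{pair}
If $(G,H)$ is a $d$-pair, then

(a) $\asdim G\le d$;

(b) every non-trivial finite subgroup of $G$ has odd prime order and equals its normalizer;

(c) every elementary subgroup of $G$ is cyclic. In particular $G$ is non-elementary, and $E(g)$ is infinite cyclic and
malnormal for each $g$ of infinite order.
\end{lemma}

\pf Part (a) is lemma \ref{dim}.

Let $C\le G$ have prime order $p$. By Smith theory, its fixed set in $X$ is non-empty and connected. This set consists of
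vertices, so it is a single vertex. The normalizer of $C$ fixes this vertex; hence it equals $C$, and $p$ is odd.

Now let $F$ be a finite subgroup and let a prime $p$ divide $|F|$. A Sylow $p$-subgroup of $F$ has a central subgroup of
order $p$. So it has order $p$ and is self-normalizing, and $F$ has $(1-1/p)|F|$ elements of order $p$. This cannot happen
for two different primes, which proves (b).

By (b), an infinite elementary subgroup has no non-trivial finite normal subgroups and no involutions. So it is infinite
cyclic, and (c) follows. $\square$

\begin{lemma}\label{findP}
Let $(G,H)$ be a $d$-pair, let $x\in G$, and let $K\le G$ be non-cyclic and not conjugate to a subgroup of $H$. Then $G$
has a malnormal quasiconvex subgroup $P$, transverse to $H$ and freely generated by elements $u_0\in KxK$ and
$u_1,u_2\in K$.
\end{lemma}

\pf In this proof $m$ is a large integer, and $O(1)$ means a bound independent of $m$.

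The group $K$ is non-elementary, so it has an element $b$ of infinite order. We may assume that $b$ is not conjugate into
$H$. Indeed, suppose that $b$ lies in a conjugate $H_1$ of $H$, and take $z\in K\setminus H_1$. Then $z\notin E(b)$, because
$E(b)\le H_1$. By lemma \ref{broken}, the line labelled by $\cdots b^mzb^mz\cdots$ is a quasigeodesic with constants
independent of $m$, so $b^mz$ has infinite order. If $b^mz$ were conjugate into $H_1$, this line would lie within $O(1)$ of
one coset of $H_1$. But it has long subpaths near each of the distinct cosets $H_1$ and $b^mzH_1$, contrary to lemma
\ref{cosets}. So we can replace $b$ by $b^mz$.

Let $A=E(b)=\langle a\rangle$. It is malnormal, and it is transverse to $H$ because $H$ is malnormal. Take
$y\in K\setminus A$. Replacing $x$ by $xy$ if necessary, we have $x\notin A$. Choose $m$ with $a^m\in K$, put $m_s=10^sm$, and
define
$$u_0=a^{m_1}xa^{m_2}ya^{m_3},\qquad u_1=a^{m_4}ya^{m_5}ya^{m_6},\qquad u_2=a^{m_7}ya^{m_8}ya^{m_9}.$$
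In a reduced word in the $u_i$, merge adjacent powers of $a$. The resulting path consists of {\it $a$-segments} joined by
{\it connectors} $x^{\pm1},y^{\pm1}$. All exponents are non-zero multiples of $m$. An exponent $m_2$, $m_5$ or $m_8$
occurs only in the middle of a letter $u_0$, $u_1$ or $u_2$ respectively. By lemma \ref{broken} these paths are
quasigeodesic with constants independent of $m$. Hence $P=\langle u_0,u_1,u_2\rangle$ is free of rank $3$ and quasiconvex.

Let $f\in P\setminus\{1\}$, and let $\sigma$ be the bi-infinite path of this form corresponding to the line translated by
$f$ in the Cayley tree of $P$. If $f$ were conjugate into $H$, then $\sigma$ would lie within $O(1)$ of a coset of $H$.
Applying lemma \ref{cosets} to an $a$-segment shows that this is impossible for large $m$. So $P$ is transverse to $H$.

Suppose that also $f\in gPg^{-1}$. The tree of the coset $gP$ gives a second path $\sigma'$, at Hausdorff distance $O(1)$
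from $\sigma$. Orient both in the same direction, so that $\sigma$ contains a letter $u_i$ with exponent $+1$.

A connector of one path cannot be close to a point deep inside an $a$-segment of the other. Otherwise, by lemma
\ref{cosets}, the two $a$-segments adjacent to the connector would lie in the same coset of $A$, whereas $x,y\notin A$.
So for large $m$ the $a$-segments of $\sigma$ and $\sigma'$ correspond to each other in order, with ends within $O(1)$.
Corresponding segments lie in the same coset of $A$. Their exponents differ by $O(1)$ and are multiples of $m$, so they are
equal.

In particular, the middle segment of our letter $u_i$ in $\sigma$ corresponds to the middle segment of a letter $u_i$ in
$\sigma'$. Let $v,v'$ be the terminal vertices of these two segments. Both are followed by the connector $y$, so
$vA=v'A$ and $vyA=v'yA$. Thus $v^{-1}v'\in A\cap yAy^{-1}=\{1\}$. The two letters therefore start at the same vertex, which
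lies in $P\cap gP$. So $g\in P$, and $P$ is malnormal. $\square$

\vspace{.15cm}
We use two kinds of admissible sequences.

{\bf Type I.} An element $g$ has infinite order and is not conjugate into $H$. We take $P=E(g)=\langle a\rangle$ and
$w_n=a^{p_n}$, where $p_n$ is the $n$-th odd prime. Then $g$ has finite order in $\bar G_n$.

{\bf Type II.} The subgroup $P$ is given by lemma \ref{findP} for $K$ and $x$. We take
$$w_n=u_0\,u_1u_2\,u_1u_2^2\cdots u_1u_2^n.$$
The length of $w_n$ is quadratic in $n$, and common prefixes of its distinct cyclic permutations and their inverses have
length $O(n)$. In $\bar G_n$ the image of $x$ belongs to the image of $K$.

In both cases $P$ is free, malnormal, quasiconvex and transverse to $H$, so the results of section \ref{sc} apply.

\begin{lemma}\label{step}
Let $(G,H)$ be a $d$-pair with complex $X$, and let $(w_n)$ be of type I or II. For large $n$ the subgroup $H$ embeds
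isometrically into $\bar G_n=G/{\cal N}$, and $(\bar G_n,H)$ is a $d$-pair. Its complex contains $X/{\cal N}$ as a
subcomplex.
\end{lemma}

\pf Let $N$ be the normal closure of $w_n$ in $P$. The group $\bar P=P/N$ has order $p_n$ in type I and is free of rank $2$
in type II. By lemma \ref{isom}, for large $n$ the quotient map is an isometry on $H$, the group $\bar G_n$ is non-abelian,
and lemma \ref{filling} applies.

Thus $\bar G_n$ is hyperbolic and $H$ is quasiconvex in it. As $H$ is torsion-free, the finite intersections in lemma
\ref{filling}(a) are trivial. So $H$ is malnormal, and it is proper because $\bar P\neq\{1\}$.

Put $C=\bar P$ in type I and $C=\{1\}$ in type II. In type I we have $N=\langle w_n\rangle$. In type II we have
$P=\langle w_n\rangle*\langle u_1,u_2\rangle$, so $N$ is freely generated by the conjugates of $w_n$ by the elements of
$\langle u_1,u_2\rangle$. In both cases lemma \ref{filling}(b) shows that $\cal N$ is free on a set of conjugates
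$gw_ng^{-1}$, where the images of the elements $g$ form a left transversal of $C$ in $\bar G_n$.

In particular, $\cal N$ acts freely on $X$. So $Y=X/{\cal N}$ is aspherical with free fundamental group $\cal N$. The
stabilizers of $\bar G_n$ on $Y$ are isomorphic to those of $G$ on $X$.

Choose a vertex $o\in X$ and an edge path from $o$ to $w_no$. In type I, take the concatenation of the translates by
$1,a,\dots,a^{p_n-1}$ of a path from $o$ to $ao$. The chosen path projects to a loop in $Y$, which $C$ rotates.
Attach a disc along this loop, let $C$ rotate the disc, and extend equivariantly. This adds one disc for each coset in
$\bar G_n/C$.

The attaching loops represent, up to conjugacy, a free basis of $\pi_1(Y)$. Hence the new complex is simply connected and
acyclic, that is, contractible. It is cocompact and has dimension at most $d$. Subdivide each new disc as a cone over its
boundary. The only new points that can have non-trivial stabilizers are the centers, and their stabilizers are the conjugates
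of $C$. $\square$

\section{Proof of Theorem \ref{main}}
\pf The pair $(G_0,H)=(G,H)$ is a $d$-pair, with $X_0$ the universal cover of the given $K(G,1)$. Enumerate the following
{\it tasks}: all elements $g\in G$, and all pairs $(K,x)$, where $K$ is a $2$-generated subgroup of $G$ and $x\in\A$.
We keep the same names for images in quotients. Put $s_0=1$.

Suppose that a $d$-pair $(G_j,H)$, its complex $X_j$ and a number $s_j$ have been constructed. Consider the $j$-th task.
If it is an element which in $G_j$ has infinite order and is not conjugate into $H$, take a sequence of type I for it.
If it is a pair $(K,x)$, where $K$ is non-cyclic and not conjugate into $H$ in $G_j$, take a sequence of type II.
Let $\bar G_n$ be the resulting quotients of $G_j$. In all other cases put $\bar G_n=G_j$; the conclusions of lemmas
\ref{uniform} and \ref{step} then hold trivially.

Now make the choices in the following order. Take $k_j$ from lemma \ref{uniform}. Take $S_j$ and $D_j$ from lemma
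\ref{reset} for $Y=G_j$, $k=(d+1)k_j$ and $r=s_j$. Take $E_j$ from lemma \ref{uniform} for $S=S_j$. None of these numbers
depends on $n$. So we can choose $n$ so large that $\bar G_n$ is $(k_j,S_j,E_j)$-colorable, lemma \ref{step} holds, and
the map $G_j\to\bar G_n$ is $L_j$-injective, with $L_j$ as in lemma \ref{limit}. Put $G_{j+1}=\bar G_n$ and
$s_{j+1}=\max\{S_j,j\}$.

Let $M$ be the inductive limit and $\phi:G\to M$ the natural map. By lemmas \ref{pair}(a) and \ref{limit} we have
$\asdim M\le d$. This is part 2).

Any finite set of equalities in $M$ already holds in some $G_j$. Since $H$ is isometrically embedded, malnormal and proper
in every $G_j$, and $G$ is finitely generated, part 3) follows. For the same reason, a non-trivial element of finite order
in $M$ has prime order.

By the tasks of the first kind, each element of infinite order in $M$ is conjugate into $H$. If a $2$-generated subgroup of
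$M$ is neither cyclic nor conjugate into $H$, then the same was true at every stage. By the tasks of the second kind, it
contains $\A$ and so equals $M$.

Let $L$ be a proper subgroup of $M$ and let $a\in L\setminus\{1\}$. For each $b\in L$, the subgroup $\langle a,b\rangle$ has
prime order or is conjugate into $H$. If $a$ has finite order, only the first case is possible, and $L=\langle a\rangle$.
Otherwise every $\langle a,b\rangle$ lies in a conjugate of $H$. By malnormality only one such conjugate contains $a$, so
it contains $L$. This proves 4).

If $M$ were finite, it would be finitely presented and would coincide with some $G_j$, which is impossible. A non-trivial
normal subgroup of $M$ cannot be conjugate into $H$, by 3). A normal subgroup of prime order would give one in some $G_j$,
contrary to lemma \ref{pair}. By 4), $M$ is simple. This proves 1).

It remains to prove 5). Let $G=\pi_1(V)$, where $V$ is a triangulated closed hyperbolic $d$-manifold, and take
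$X_0=\tilde V$. By lemma \ref{step}, the complex $X_j$ contains as a subcomplex the covering space $V_j$ of $V$ with deck
group $G_j$. Fix a bounded open set $O\subset\tilde V$ with $GO=\tilde V$. Choose $r$ so that $gO\cap O\ne\emptyset$ implies
$|g|\le r$.

Suppose that $\asdim M<d$, so that $M$ is $(d,r,D)$-colorable for some $D$. Choose $j$ such that $G_j\to M$ is
$(2D+r)$-injective, and pull the coloring back to $G_j$. A monochromatic $r$-chain in $G_j$ stays within $D$ of its first
point. Indeed, by induction each point of the chain is within $D+r$ of the first one, while their images are within $D$, and
injectivity applies.

For each $r$-component $Z$ of a color class in $G_j$, take the union of the $Z$-translates of the image of $O$ in $V_j$.
These unions form a locally finite, uniformly bounded open cover of $V_j$. Sets of the same color are disjoint, so the
nerve $W$ of the cover has dimension less than $d$.

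The complex $X_j$ is contractible and has a proper cocompact action, so it is uniformly contractible. Hence the inclusion
$V_j\to X_j$ is properly homotopic to a composition of proper maps $V_j\to W\to X_j$. It therefore induces the zero map on
$d$-dimensional locally finite homology with coefficients in $\Z/2\Z$. But the sum of all $d$-simplices of $V_j$ is a
non-zero locally finite cycle, and $X_j$ has no cells of dimension $d+1$. This contradiction completes the proof. $\square$

\section{Proofs of the Corollaries}
\underline{Proof of corollary \ref{tarski}.} Closed hyperbolic manifolds exist in every dimension $d\ge2$. Apply theorem
\ref{main} to the fundamental group of one of them, with $H=\{1\}$. The group $M$ is not cyclic, so it is periodic by 4).
It is generated by any two non-commuting elements. $\square$

\vspace{.15cm}
\underline{Proof of corollary \ref{kazhdan}.} Take for $G$ a torsion-free cocompact lattice in $Sp(2,1)$, and let $H=\{1\}$.
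Property (T) passes to $M$, and an infinite group with this property is non-amenable. Finite asymptotic dimension implies
property A \cite{HR}, which is equivalent to exactness \cite{Oz}. $\square$

\vspace{.15cm}
\underline{Proof of corollary \ref{thrifty}.} Let $d=\asdim H$. By \cite{BM,BL}, $d$ is the cohomological dimension of $H$.
Since $d\ge3$, there is a finite $K(H,1)$ of dimension $d$ \cite[VIII.7]{Br}. Apply theorem \ref{main} to $G=H*\Z$, generated
by a finite generating set of $H$ and a generator of $\Z$. The free factor $H$ is malnormal and isometrically embedded in $G$.
Parts 2) and 3) give $\asdim M=d$, and the remaining claims are parts 1) and 4). $\square$

\begin{thebibliography}{99}
\bibitem{AF} G. Arzhantseva, M. Finn-Sell, {\it Lacunary hyperbolic groups with fast injectivity radius growth and enough
loxodromic elements are selfless}, arXiv:2606.20456.
\bibitem{BD} G. Bell, A. Dranishnikov, {\it Asymptotic dimension}, Topology Appl. 155 (2008).
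\bibitem{BM} M. Bestvina, G. Mess, {\it The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).
\bibitem{Bow} B. Bowditch, {\it Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).
\bibitem{Br} K. Brown, {\it Cohomology of groups}, Springer, 1982.
\bibitem{BL} S. Buyalo, N. Lebedeva, {\it Dimensions of locally and asymptotically self-similar spaces}, St. Petersburg
Math. J. 19 (2008).
\bibitem{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward, R. Tucker-Drob, {\it Borel asymptotic dimension and hyperfinite
equivalence relations}, Duke Math. J. 172 (2023).
\bibitem{CG} R. Coulon, D. Gruber, {\it Small cancellation theory over Burnside groups}, Adv. Math. 353 (2019).
\bibitem{Er} K. Ersoy, {\it Non-sofic Tarski monsters}, arXiv:2610.42140.
\bibitem{Gr} M. Gromov, {\it Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.
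\bibitem{HR} N. Higson, J. Roe, {\it Amenable group actions and the Novikov conjecture}, J. Reine Angew. Math. 519 (2000).
\bibitem{Min} A. Minasyan, {\it On residualizing homomorphisms preserving quasiconvexity}, Comm. Algebra 33 (2005).
Statements are numbered as in the arXiv version.
\bibitem{Ol} A. Ol'shanskii, {\it On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra
Comput. 3 (1993).
\bibitem{OOS} A. Ol'shanskii, D. Osin, M. Sapir, {\it Lacunary hyperbolic groups}, Geom. Topol. 13 (2009).
\bibitem{Os1} D. Osin, {\it Asymptotic dimension of relatively hyperbolic groups}, Int. Math. Res. Not. 2005, no. 35.
\bibitem{Os2} D. Osin, {\it Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems},
Mem. Amer. Math. Soc. 179 (2006).
\bibitem{Os3} D. Osin, {\it Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).
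\bibitem{Oz} N. Ozawa, {\it Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris 330 (2000).
\bibitem{PS} N. Petrosyan, B. Sun, {\it Cohomology of group theoretic Dehn fillings II}, Adv. Math. 437 (2024).
\bibitem{Roe} J. Roe, {\it Hyperbolic groups have finite asymptotic dimension}, Proc. Amer. Math. Soc. 133 (2005).
\bibitem{Sl} L. Sledd, {\it Assouad--Nagata dimension of finitely generated $C'(1/6)$ groups}, arXiv preprint, 2020.
\bibitem{Sm} J. Smith, {\it The asymptotic dimension of the first Grigorchuk group is infinity}, Rev. Mat. Complut. 20 (2007).
\bibitem{Sun} B. Sun, {\it Cohomology of group theoretic Dehn fillings I: Cohen--Lyndon type theorems}, J. Algebra 542 (2020).
\bibitem{Ya} T. Yamauchi, {\it Hereditarily infinite-dimensional property for asymptotic dimension and graphs with large
girth}, Fund. Math. 236 (2017).
\end{thebibliography}

\end{document}
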